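# TANGENT CONES AND TOPOLOGY UNDER INTERMEDIATE RICCI CURVATURE BOUNDS

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

Lower bounds on the $k$-th intermediate Ricci curvature of an $n$-manifold interpolate between lower bounds on sectional curvature ($k=1$) and on Ricci curvature ($k=n-1$). In the absence of collapsing, the first gives unique tangent cones and topological finiteness, while the second gives neither. We prove that tangent cones are unique for every $k\le n-2$, which is the optimal range. In the same range, balls of almost Euclidean volume have bi-Lipschitz charts.

For $k=2$ and $n\ge4$ we prove the Grove–Petersen–Wu finiteness theorem, and show that a complete manifold with $\mathrm{Ric}_2\ge0$ and Euclidean volume growth is diffeomorphic to $\mathbf R^n$. The method adapts the plane-by-plane analysis which Harvey and Lawson used for tangents to plurisubharmonic functions.

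## TABLE OF CONTENTS

1. Introduction.
2. The Comparison Theorem.
3. The Uniqueness Theorem.
4. The Lipschitz Theorem.
5. The Handlebody Theorem.
6. The Rigidity and Finiteness Theorems.

Appendix A. Examples and Remaining Questions.

## 1. Introduction.

Let $M$ be a complete connected Riemannian manifold of dimension $n\ge3$. For $1\le k\le n-1$ and $\kappa\ge0$, the condition $\mathrm{Ric}_k\ge-k\kappa^2$ means that

$$\sum_{i=1}^k\sec(e_0,e_i)\ \ge\ -k\kappa^2\qquad\text{for all orthonormal } e_0,\dots,e_k. \tag{1.1}$$

By averaging, it implies the same condition for every larger $k$. In particular the Bishop–Gromov inequality holds. Writing $B_R=B_R(p)$, the **density**

$$\Theta(R)\ =\ e^{-n\kappa R}\,R^{-n}\,\mathrm{vol}(B_R) \tag{1.2}$$

is non-increasing, and $\Theta(0+)$ is the volume $\omega_n$ of the Euclidean unit ball.

**Definition 1.1.** A **noncollapsed $\mathrm{Ric}_k$-limit** is a pointed Gromov–Hausdorff limit $X$ of $n$-manifolds $(M_i,p_i)$ which satisfy (1.1) with a fixed $\kappa$ and have $\inf_i\mathrm{vol}\,B_1(p_i)>0$. A **tangent cone** at $x\in X$ is a pointed limit of $(X,d/r_j,x)$ with $r_j\to0$. Tangent cones **at infinity** are defined with $r_j\to\infty$. We say that $M$ has **Euclidean volume growth** if $\inf_R R^{-n}\mathrm{vol}(B_R)>0$.

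For $k=1$, tangent cones are unique [BGP]. Bounds on volume and diameter leave only finitely many topological types [GP], [GPW]. Non-negative curvature with Euclidean volume growth forces $M\cong\mathbf R^n$ [MT]. All three facts rest on Toponogov's theorem, and all three fail for $k=n-1$ [P₁], [P₂], [CN], [Me]. The problem considered here is what happens in between, where Toponogov's theorem is not available.

For tangent cones the answer is complete.

**THE UNIQUENESS THEOREM.** *Let $k\le n-2$. A noncollapsed $\mathrm{Ric}_k$-limit has exactly one tangent cone at each point, up to pointed isometry. A manifold with $\mathrm{Ric}_k\ge0$ and Euclidean volume growth has exactly one tangent cone at infinity.*

No regularity of the cone is assumed. For comparison, the uniqueness theorem of Colding and Minicozzi [CM] for Einstein manifolds requires a cone with smooth cross-section.

**THE LIPSCHITZ THEOREM.** *For each $\epsilon>0$ there is $\delta=\delta(n,\epsilon)>0$ such that, if $\mathrm{Ric}_{n-2}\ge-(n-2)\delta^2$ and $\mathrm{vol}(B_{20})\ge(1-\delta)\omega_n20^n$, then $B_1$ has a $(1+\epsilon)$-bi-Lipschitz embedding in $\mathbf R^n$.*

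For sectional curvature this is contained in [BGP]. For Ricci curvature, Cheeger and Colding [CC₂] obtain a bi-Hölder embedding.

**Definition 1.2.** A **$j$-handlebody** in $M$ is a compact connected smooth domain built from handles of index at most $j$.

**THE HANDLEBODY THEOREM.** *Suppose $k\le n-2$, $\mathrm{Ric}_k\ge-k\kappa^2$, $\kappa\rho\le1$ and $\mathrm{vol}(B_\rho)\ge v\rho^n$ with $v>0$. Then there is a $(k-1)$-handlebody $D$ with*
$$B_{\rho/C}\subset D\subset B_\rho,\qquad C=C(n,v).$$

In particular, if $\mathrm{Ric}_k\ge0$ and the volume growth is Euclidean, then the homology of $M$ vanishes in degrees $\ge k$. When $k=2$ the handlebody can be replaced by a smooth ball. This has two consequences.

**THE RIGIDITY THEOREM.** *If $n\ge4$, $\mathrm{Ric}_2\ge0$ and $M$ has Euclidean volume growth, then $M$ is diffeomorphic to $\mathbf R^n$.*

**THE FINITENESS THEOREM.** *Fix $n\ge4$ and $v,d>0$. The closed $n$-manifolds with*
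$$\mathrm{Ric}_2\ge-2,\qquad \mathrm{vol}\ge v,\qquad \mathrm{diam}\le d$$
*fall into finitely many homeomorphism types, and into finitely many diffeomorphism types if $n\ge5$.*

In dimension three, $\mathrm{Ric}_2$ is the Ricci curvature, and finiteness of homotopy types is due to Zhu [Z]. In higher dimensions, Ricci flow gives rigidity [HeL] and finiteness [BCW] under the stronger condition PIC1. Shen [Sh] and Xia [X] controlled the topology of open manifolds with $\mathrm{Ric}_k\ge0$ under additional hypotheses, such as strict positivity, small diameter growth, or a rate of convergence for $\Theta$. In the other direction, Reiser and Wraith [RW] showed that Gromov's Betti number bound fails for $\mathrm{Ric}_k>0$ when $k\ge\lfloor n/2\rfloor+2$. To my knowledge the theorems above were open, without extra hypotheses, for every $k$ with $2\le k\le n-2$ to which they apply.

The main idea comes from Harvey and Lawson [HL₁]. They restrict a plurisubharmonic function to each plane of a family, where it has a classical density. A Fubini argument transfers this information to the tangent. When the planes overlap enough, they all have the same density and the tangent is unique.

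Here the planes are the $k$-planes orthogonal to a minimizing geodesic, and each satisfies its own Bishop–Gromov inequality. When $k=n-1$ there is only one such plane. When $k\le n-2$ there are enough of them that the single density $\Theta$ controls every direction, with an error that is *linear* in the drop of $\Theta$. The Fubini step is supplied by the segment inequality. The result is a Toponogov theorem in the mean, proved in Section 2. The topological theorems apply the same control to the distance from a minimal set.

## 2. The Comparison Theorem.

From now on $k\le n-2$ and (1.1) holds. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $n$.

Let $\Sigma\subset M$ be compact and non-empty, and put $t=\mathrm{dist}(\Sigma,\cdot)$. Off $\Sigma$ this function is locally semiconcave. Hence it has a second order Taylor expansion almost everywhere, and the singular part of its distributional Hessian is non-positive. The symbols $\mathrm{Hess}\,t$ and $\Delta t$ refer to the pointwise derivatives. Thus

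$$-\int\langle\nabla\psi,\nabla t\rangle\ \le\ \int\psi\,\Delta t \tag{2.1}$$

for Lipschitz $\psi\ge0$ with compact support in $M-\Sigma$. On the $(n-1)$-dimensional space $(\nabla t)^\perp$ define

$$Q=\Big(\frac1t+\kappa\Big)g-\mathrm{Hess}\,t,\qquad q=\mathrm{tr}\,Q=(n-1)\Big(\frac1t+\kappa\Big)-\Delta t. \tag{2.2}$$

**Lemma 2.1.** *At each point where $t$ is twice differentiable, $q\ge0$ and*
$$-(n-3)\,q\ \le\ Q(e,e)\ \le\ q\qquad\text{for all unit vectors } e\perp\nabla t. \tag{2.3}$$

**Proof.** Let $\gamma:[0,b]\to M$ be the segment from $\Sigma$ to the point, and let $W\perp\nabla t$ be a $k$-plane. Extend an orthonormal basis of $W$ to parallel fields $e_i$ along $\gamma$. Apply the second variation formula to the fields $je_i$, where $j(\tau)=\sinh\kappa\tau/\sinh\kappa b$, or $j=\tau/b$ if $\kappa=0$. By (1.1),
$$\mathrm{tr}_W\mathrm{Hess}\,t\ \le\ k\int_0^b(j'^2+\kappa^2j^2)\ \le\ k\Big(\frac1b+\kappa\Big).$$
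So $\mathrm{tr}_WQ\ge0$ for every such $W$. By averaging, $Q$ has non-negative trace on every subspace of $(\nabla t)^\perp$ of dimension at least $k$.

Since $k\le n-2$, this applies to the orthogonal complement of $e$ in $(\nabla t)^\perp$, and gives $Q(e,e)\le q$. Now complete $e$ to an orthonormal basis of $(\nabla t)^\perp$ and apply this upper bound to the other $n-2$ vectors. The lower bound follows. ∎

The linear algebra in this lemma is a case of [HL₁, Lemma A.2].

For the rest of the section take $\Sigma=\{p\}$ and write $r$ for $t$. Off the cut locus of $p$, which is a closed null set, define the **radial contraction**
$$\Phi_s(x)=\exp_p\big(s\exp_p^{-1}x\big),\qquad 0<s\le1.$$
It is injective. Since $\Delta r\le(n-1)(1/r+\kappa)$, its Jacobian is at least $s^ne^{-n\kappa(1-s)r}$. The measures
$$m_R=e^{-n\kappa R}R^{-n}\,\mathrm{vol}\big|_{B_R}$$
have total mass $\Theta(R)$, and the Jacobian bound says that
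$$(\Phi_s)_*m_R\ \le\ m_{sR}. \tag{2.4}$$

**THEOREM 2.2. (Comparison in the Mean).** *If $\kappa R\le1$ and $0<s<1$, then*
$$\iint\left[\frac{d(x,y)}R-\frac{d(\Phi_sx,\Phi_sy)}{sR}\right]^+dm_R(x)\,dm_R(y)\ \le\ C\big(\Theta(2sR)-\Theta(2R)\big). \tag{2.5}$$

When $\sec\ge0$ the integrand vanishes, by Toponogov's theorem.

**Proof.** Put $u=r^2/2$ and $h=n(rq+\kappa r)$. Off the cut locus, (2.3) gives
$$\mathrm{Hess}\,u\ \le\ (1+h)\,g. \tag{2.6}$$

We first estimate $h$. Let $V(a)=\mathrm{vol}(B_a)$, a locally Lipschitz function. If $\mathcal A$ is the volume density in polar coordinates, then $\mathcal A\,\Delta u=\partial_r(r\mathcal A)$. Integrating along each ray, up to $a$ or to the cut point, shows that $\int_{B_a}\Delta u\ge aV'(a)$ for almost every $a$. Since $rq+\kappa r=n+n\kappa r-\Delta u$, we obtain
$$\int_{B_a}h\ \le\ n\big((n+n\kappa a)V-aV'\big)\ =\ n\,e^{n\kappa a}a^{n+1}|\Theta'(a)|. \tag{2.7}$$

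Next we recall the segment inequality [CC₁, Theorem 2.11]. Let $\sigma_{xy}$ be the minimizing geodesic from $x$ to $y$, which is unique for almost every pair. If $\kappa a\le1$ and $f\ge0$ is Borel, then
$$\iint_{B_a\times B_a}\Big(\int_{\sigma_{xy}}f\Big)\,dx\,dy\ \le\ C\,a\,V(a)\int_{B_{2a}}f. \tag{2.8}$$
In particular, almost every $\sigma_{xy}$ meets the cut locus of $p$ in a set of zero length.

Set $\ell(s)=d(\Phi_sx,\Phi_sy)$, a Lipschitz function of $s$. By (2.4) and Fubini's theorem, the following holds for almost every $(x,y,s)$. The points $\Phi_sx$ and $\Phi_sy$ are distinct, neither is a cut point of the other, and the segment $\sigma$ joining them meets the cut locus of $p$ in zero length.

We have $s\,\partial_s\Phi_s=\nabla u\circ\Phi_s$. The function $u\circ\sigma$ is semiconcave, and is smooth near its endpoints. So the first variation formula and (2.6) give
$$s\,\ell'(s)=(u\circ\sigma)'(\ell)-(u\circ\sigma)'(0)\ \le\ \ell+\int_\sigma h.$$
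That is, $(\ell/s)'\le s^{-2}\int_\sigma h$. Integrate over $x$ and $y$, and use (2.4), (2.8) and (2.7) in turn. For almost every $s$,
$$\iint\big[(\ell/s)'\big]^+dm_R\,dm_R\ \le\ C\,s^{-2}(sR)^{1-n}\int_{B_{2sR}}h\ \le\ C\,R^2\,|\Theta'(2sR)|.$$
Integrating from $s$ to $1$ and dividing by $R$ proves (2.5). ∎

Letting $s\to0$ and applying Fatou's lemma gives the following.

**Corollary 2.3.** *If $\kappa R\le1$, then*
$$\iint\Big[d(x,y)-\big|\exp_p^{-1}x-\exp_p^{-1}y\big|\Big]^+dm_R\,dm_R\ \le\ C\,R\,\big(\omega_n-\Theta(2R)\big).$$

## 3. The Uniqueness Theorem.

Theorem 2.2 yields enough monotone quantities to determine a tangent cone. Fix $N\ge1$ and a monomial $f$, with coefficient $1$, in variables $d_{ij}$, $0\le i<j\le N$. With $x_0=p$, set
$$I_f(R)=\int f\Big(\frac{d(x_i,x_j)}R\Big)\,dm_R(x_1)\cdots dm_R(x_N). \tag{3.1}$$

**THEOREM 3.1. (Monotonicity).** *There is a constant $C_f$, depending only on $n$, $N$ and $f$, such that $I_f(R)+C_f\,\Theta(2R)$ is non-increasing in the range $\kappa R\le1$.*

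**Proof.** The arguments of $f$ lie in $[0,2]$. There $f$ is non-negative, Lipschitz, and non-decreasing in each variable. Hence
$$f(a)\le f(b)+\mathrm{Lip}(f)\sum(a_{ij}-b_{ij})^+.$$
Take $a_{ij}=d(x_i,x_j)/R$ and $b_{ij}=d(\Phi_sx_i,\Phi_sx_j)/(sR)$, and note that $a_{0j}=b_{0j}$. By (2.4), the integral of $f(b)$ is at most $I_f(sR)$. The other terms are bounded by (2.5), since $m_R$ has mass at most $\omega_n$. Therefore
$$I_f(R)\le I_f(sR)+C_f\big(\Theta(2sR)-\Theta(2R)\big).\qquad∎$$

**Proof of the Uniqueness Theorem.** We use volume convergence [C], [CC₂, Theorem 5.9]. Along a noncollapsed convergent sequence with Ricci curvature bounded below, the Riemannian measures converge to the Hausdorff measure $\mathcal H^n$ of the limit. This measure has full support and, by the Bishop–Gromov inequality, gives no mass to distance spheres. So $I_f(R)$ and $\Theta(R)$ are defined on the limit, and they converge along the sequence.

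It follows that Theorem 3.1 holds at each point $x$ of a noncollapsed $\mathrm{Ric}_k$-limit $X$. Both $I_f$ and $\Theta$ are bounded, and $\Theta$ is monotone. Hence
$$L_f=\lim_{R\to0}I_f(R)$$
exists. A tangent cone $(Z,o)$ at $x$ is itself a noncollapsed limit of rescaled manifolds. Defining $I_f^Z$ with $\kappa=0$, we conclude that
$$I_f^Z(a)=L_f\qquad\text{for all } a>0. \tag{3.2}$$
The right side does not depend on $Z$.

The rest is the argument of Gromov's reconstruction theorem [G]. Let $Z$ and $Z'$ be two tangent cones, and fix $a$ and $N$. Push the product measure on $\overline B_a(o)^N$ forward by the map which records all distances among $o,x_1,\dots,x_N$. Do the same for $Z'$. By (3.2) these two compactly supported measures have the same moments, so they are equal. Their supports are the sets of all distance matrices occurring in the two closed balls.

Thus each finite subset of $\overline B_a(o)$ containing $o$ embeds isometrically in $\overline B_a(o')$, with $o\mapsto o'$. By compactness the whole ball embeds, and likewise in the other direction. An isometric embedding of a compact metric space in itself is onto. So the two pointed balls are isometric. Letting $a\to\infty$ and using the Arzelà–Ascoli theorem gives a pointed isometry $Z\to Z'$.

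If $\mathrm{Ric}_k\ge0$, then Theorem 3.1 holds for all $R$. Euclidean volume growth makes the blow-downs noncollapsed, and the same proof applies with $R\to\infty$. ∎

## 4. The Lipschitz Theorem.

The chart will be a mollified Gromov–Hausdorff approximation. Corollary 2.3 controls its derivative at every point.

**Proof of the Lipschitz Theorem.** It suffices to consider a sequence $(M_i,p_i)$ satisfying the hypotheses with $\delta_i\to0$. By [C] and [CC₂], the balls $B_8(p_i)$ converge, with their measures, to the Euclidean ball of radius $8$. Choose Borel maps $G_i:B_8(p_i)\to\mathbf R^n$ realizing this convergence, with $G_i(p_i)=0$.

Fix a smooth $\chi\ge0$ with $\chi(0)>0$ which vanishes on $[1,\infty)$. On $B_4(p_i)$ define
$$F_i(x)=\frac{\int\chi\big(d(x,a)^2\big)\,G_i(a)\,da}{\int\chi\big(d(x,a)^2\big)\,da}.$$
Cut loci have measure zero, so dominated convergence shows that $F_i$ is $C^1$.

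Take any points $x_i\in B_4(p_i)$, and identify $T_{x_i}M_i$ isometrically with $\mathbf R^n$. Let $\pi_i$ be the image of the volume on $B_1(x_i)$ under
$$a\ \mapsto\ (y,z)=\big(\exp_{x_i}^{-1}a,\ G_i(a)-G_i(x_i)\big).$$
Pass to a subsequence with $\pi_i\to\pi$. Both marginals of $\pi$ are Lebesgue measure on the unit ball. For the first marginal this follows from Bishop's inequality and $\mathrm{vol}\,B_1(x_i)\to\omega_n$.

The density of $B_2(x_i)$ tends to $\omega_n$. So Corollary 2.3 at $x_i$ gives $|z-z'|\le|y-y'|$ for $\pi\otimes\pi$-almost all pairs. The two sides have the same integral, and hence they agree on the support. Also $|z|=|y|$ there. It follows that $z=Oy$ on the support of $\pi$, for some orthogonal matrix $O$.

Consequently $F_i(x_i)-G_i(x_i)\to0$. Differentiating under the integral sign, and then integrating by parts, gives
$$dF_i(x_i)\,w\ \longrightarrow\ \frac{-2\int\chi'(|y|^2)\,\langle w,y\rangle\,Oy\,dy}{\int\chi(|y|^2)\,dy}\ =\ Ow.$$
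The points $x_i$ were arbitrary. So, uniformly on $B_4(p_i)$, we have $F_i-G_i\to0$, and the singular values of $dF_i$ tend to $1$.

Let $U\subset\mathbf R^n$ be the open ball of radius $3$. For large $i$ the map $F_i:F_i^{-1}(U)\to U$ is a proper local diffeomorphism, and hence a covering. The component containing $B_2(p_i)$ is therefore mapped diffeomorphically onto $U$. Segments between points of $B_1(p_i)$ lie in $B_2(p_i)$, and $U$ is convex. So the bounds on $dF_i$ and its inverse give the two Lipschitz estimates. ∎

## 5. The Handlebody Theorem.

We first treat a scale at which the density is nearly constant.

**Proposition 5.1.** *Given $v>0$, there are $R>4$ and $\delta>0$, depending only on $n$ and $v$, with the following property. If*
$$\kappa R\le1,\qquad\Theta(R)\ge v,\qquad\Theta(1)-\Theta(R)\le\delta,$$
*then there is a $(k-1)$-handlebody $D$ with $B_1\subset D\subset B_4$.*

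**Proof of the Handlebody Theorem.** The hypotheses give $e^{-n}v\le\Theta\le\omega_n$ on $(0,\rho]$. Take $R$ and $\delta$ from Proposition 5.1 for the constant $e^{-n}v$, and fix an integer $N>\omega_n/\delta$. For some $a=\rho R^{-i}$ with $1\le i\le N$ we have $\Theta(a)-\Theta(aR)\le\delta$. Rescale so that $a=1$ and apply the proposition. The theorem follows with $C=R^N$. ∎

The proof of Proposition 5.1 needs three lemmas.

**Definition 5.2.** A smooth function $f$ is **strictly $k$-plurisubharmonic** at $x$ if $\mathrm{tr}_W\mathrm{Hess}\,f>0$ for every $k$-plane $W\subset T_xM$. A compact set $\Sigma$ is **$k$-minimal at** $x\in\Sigma$ if no such function, restricted to $\Sigma$, has a local maximum at $x$.

Sets of this kind appear in [W]. The first lemma is a version of the Hahn–Banach duality of Harvey and Lawson (see [HL₂]).

**Lemma 5.3.** *Let $K$ and $L$ be disjoint non-empty compact subsets of a compact set $Y\subset M$. At least one of the following holds.*

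(a) *Some $f\in C^\infty(M)$ is strictly $k$-plurisubharmonic on $Y$, negative on $K$ and positive on $L$.*

(b) *Some non-empty compact $\Sigma\subset Y$ is $k$-minimal at all of its points.*

(c) *Some compact $\Sigma\subset Y$ meets $L$ and is $k$-minimal at all of its points outside $K$.*

**Proof.** Let $\mathcal G$ be the bundle of tangent $k$-planes over $Y$. Suppose (a) fails. Then the triples $(\mathrm{tr}_W\mathrm{Hess}\,f,\,-f|_K,\,f|_L)$ form a subspace of $C(\mathcal G)\times C(K)\times C(L)$ which misses the open cone of positive triples. By the Hahn–Banach theorem there are non-negative measures $T,\mu,\lambda$ on $\mathcal G,K,L$, not all zero, with
$$\int\mathrm{tr}_W\mathrm{Hess}\,f\,dT+\int f\,d\lambda=\int f\,d\mu\qquad\text{for all } f. \tag{5.1}$$
Taking $f=1$ shows that $\mu$ and $\lambda$ have equal mass. Let $\Sigma$ be the union of the support of $\lambda$ and the projection to $Y$ of the support of $T$. It is non-empty.

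We claim that $\Sigma$ is $k$-minimal at each of its points $x\notin\mathrm{supp}\,\mu$. If not, take $\varphi$ strictly $k$-plurisubharmonic at $x$, with a local maximum $\varphi(x)=0$ on $\Sigma$. Subtracting a small multiple of $d(x,\cdot)^2$ makes the maximum strict. Choose a small closed ball $U$ about $x$ which misses $\mathrm{supp}\,\mu$, on which $\varphi$ is strictly $k$-plurisubharmonic, and such that $\varphi<-\epsilon<0$ on $\Sigma\cap\partial U$.

Let $\chi$ be smooth and convex, zero on $(-\infty,-\epsilon]$, with $\chi'>0$ elsewhere. Let $\zeta\ge0$ be a cutoff supported in the interior of $U$ and equal to $1$ near $\Sigma\cap U\cap\{\varphi\ge-\epsilon\}$. Put $f=\zeta\,\chi(\varphi)$. Near each point of $\Sigma$, this function equals either $\chi(\varphi)$ or $0$. So both integrands on the left of (5.1) are non-negative over $\Sigma$ and positive over $x$. The left side is then positive and the right side is zero, which proves the claim.

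If $\lambda=0$, then $\mu=0$ and (b) holds. Otherwise (c) holds. ∎

In the next two lemmas $t=\mathrm{dist}(\Sigma,\cdot)$, and $q$ is defined by (2.2). They are related to the tube estimates for submanifolds in [Ch].

**Lemma 5.4.** *Suppose $t$ is twice differentiable at $y\notin\Sigma$, that $\kappa\,t(y)\le1$, and that $\Sigma$ is $k$-minimal at the point $x$ nearest to $y$. Then $q(y)\ge1/t(y)$.*

**Proof.** Put $b=t(y)$ and let $\gamma:[0,b]\to M$ be the segment from $x$ to $y$. Given $\epsilon>0$, choose a smooth $\psi\le t$ near $y$ with $\psi(y)=b$ and $\mathrm{Hess}\,\psi=\mathrm{Hess}\,t-\epsilon g$ at $y$.

For small $w\in T_xM$, let $w(\tau)$ be its parallel transport along $\gamma$. Let $\mathcal L(w)$ be the length of the curve $c_w(\tau)=\exp_{\gamma(\tau)}w(\tau)$. Define a smooth function near $x$ by
$$\varphi(\exp_xw)=\psi\big(c_w(b)\big)-\mathcal L(w).$$
If $\exp_xw\in\Sigma$, then $t(c_w(b))\le\mathcal L(w)$. Hence $\varphi\le0=\varphi(x)$ on $\Sigma$ near $x$. The variation formulas give $\nabla\varphi(x)=\dot\gamma(0)$ and, for unit $w\perp\dot\gamma(0)$,
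$$\mathrm{Hess}\,\varphi(w,w)=\mathrm{Hess}\,\psi\big(w(b),w(b)\big)+\int_0^b\sec\big(\dot\gamma,w(\tau)\big)\,d\tau. \tag{5.2}$$

Some $k$-plane orthogonal to $\dot\gamma(0)$ has $\mathrm{tr}\,\mathrm{Hess}\,\varphi\le0$. Otherwise, by compactness of the Grassmannian, $e^{A\varphi}$ would be strictly $k$-plurisubharmonic at $x$ for large $A$, contrary to minimality. Transport this plane to $y$, use (5.2) and (1.1), and let $\epsilon\to0$. We obtain a $k$-plane $W\perp\nabla t(y)$ with
$$\mathrm{tr}_W\mathrm{Hess}\,t\le k\kappa^2b\le k\kappa.$$
Thus $\mathrm{tr}_WQ\ge k/b$. On the other hand, $\mathrm{tr}_WQ\le kq$ by (2.3). ∎

**Lemma 5.5.** *If $\Sigma\subset\overline B_4$, $R\ge2$ and $\kappa R\le1$, then*
$$\int_{\{2\le t\le R\}}q\,t^{1-n}\ \le\ C. \tag{5.3}$$

**Proof.** Let $\eta$ equal $1$ on $[2,R]$, vanish outside $[1,2R]$, and be linear on the two remaining intervals. Apply (2.1) with $\psi=\eta(t)\,t^{1-n}$. The terms in $\psi/t$ cancel, leaving
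$$\int\psi\,q\ \le\ \int\big(\eta'(t)+(n-1)\kappa\,\eta(t)\big)\,t^{1-n}.$$
Bishop's inequality gives $\mathrm{vol}\{t\le a\}\le Ca^n$ for $1\le a\le2R$. Since $\eta'\le0$ outside $[1,2]$, the right side is at most $C(1+\kappa R)$. Finally, $q\ge0$. ∎

**Proof of Proposition 5.1.** Take $R=40\cdot2^J$, with $J$ large and to be fixed below. Apply Lemma 5.3 to
$$Y=\overline B_4,\qquad K=\overline B_1,\qquad L=\{r=4\}.$$
The set $L$ is non-empty for large $J$, since $\mathrm{vol}(B_R)\ge vR^n$.

Suppose (b) or (c) holds. In case (c) choose $x_0\in\Sigma\cap L$, and in case (b) choose any $x_0\in L$. We have $B_1(x_0)\subset B_5\subset B_9(x_0)$. So the Bishop–Gromov inequality at $x_0$ gives $m_5(B_1(x_0))\ge cv$. Set $\delta=cv/2$.

For $0\le j<J$ put
$$T_j=40\cdot2^j,\qquad A_j=\Phi_{5/T_j}^{-1}\big(B_1(x_0)\big)\ \subset\ B_{T_j}.$$
By (2.4), the measure $m_5-(\Phi_{5/T_j})_*m_{T_j}$ is non-negative. Its mass is $\Theta(5)-\Theta(T_j)\le\delta$. Therefore
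$$m_{T_j}(A_j)\ \ge\ \delta. \tag{5.4}$$
On $A_j$ we have $3T_j/5<r<T_j$. So these sets are disjoint, and $T_j/2<t<2T_j\le R$ on $A_j$.

Next, $\Sigma$ is $k$-minimal at every point nearest to a given $y\in A_j$. In case (b) this is automatic. In case (c), the segment from $p$ to $y$ passes through a point $z\in B_1(x_0)$, and $r(z)>3$. Hence
$$t(y)\le d(y,x_0)<r(y)-r(z)+1<r(y)-2<\mathrm{dist}(y,K),$$
and no nearest point lies in $K$.

Lemma 5.4 and (5.4) now give
$$\int_{A_j}q\,t^{1-n}\ \ge\ (2T_j)^{-n}\,\mathrm{vol}(A_j)\ \ge\ 2^{-n}\delta.$$
Summing over $j$ and using (5.3) yields $2^{-n}\delta J\le C$. We fix $J$ so large that this is false.

Thus alternative (a) holds. After a $C^2$-small perturbation, $f$ is a Morse function with $0$ as a regular value. Since $f>0$ on $L$, the set $\{f\le0\}\cap B_4$ is compact. Let $D$ be its component containing $\overline B_1$. The Hessian of $f$ is not negative definite on any $k$-plane over $D$. So every critical point in $D$ has index at most $k-1$, and $D$ is a $(k-1)$-handlebody. ∎

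This last step is the Morse theory used by Sha [Sha] and Wu [Wu].

## 6. The Rigidity and Finiteness Theorems.

In this section $k=2$ and $n\ge4$. Both theorems come from the following local statement.

**THEOREM 6.1.** *Suppose $\mathrm{Ric}_2\ge-2\kappa^2$, $\kappa\rho\le1$ and $\mathrm{vol}(B_\rho)\ge v\rho^n$ with $v>0$. Then there is a smoothly embedded closed $n$-ball $E$ with*
$$B_{\rho/C}\subset E\subset B_\rho,\qquad C=C(n,v).$$

**Proof.** By the Bishop–Gromov inequality, $\mathrm{vol}(B_s)\ge e^{-n}vs^n$ for all $s\le\rho$. The Handlebody Theorem gives a $1$-handlebody $D$ with $B_a\subset D\subset B_\rho$, where $a=\rho/C(n,v)$. The group $\pi_1(D)$ is free, and so has no torsion.

We claim that for some small $\epsilon=\epsilon(n,v)$, every loop in $B_{\epsilon a}$ is null-homotopic in $D$. The counting argument is Anderson's [A]. Any such loop based at $p$ is homotopic to a product of loops at $p$ of length at most $3\epsilon a$. Suppose one of these represents a non-trivial class $\gamma\in\pi_1(D)$. Then $\gamma$ has infinite order.

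Consider the ball of radius $a/2$ about a lift of $p$ in the universal cover of $\mathrm{Int}\,D$. Since $B_a\subset D$, this ball has compact closure, and Bishop's inequality bounds its volume by $C(n)a^n$. Using the powers of $\gamma$, we see that it contains at least $1/(12\epsilon)$ distinct lifts of each point of $B_{a/4}$. Hence
$$\frac{e^{-n}\,4^{-n}\,v}{12\,\epsilon}\ \le\ C(n).$$
This fails for small $\epsilon$, which proves the claim.

Apply the Handlebody Theorem again, at radius $\epsilon a$. We get a $1$-handlebody $D'$ with $B_{\rho/C}\subset D'\subset B_{\epsilon a}$, for a larger $C=C(n,v)$. By the claim, $\pi_1(D')\to\pi_1(D)$ is trivial. Since $D'$ is connected, it is the union of one $0$-handle $H$ and some $1$-handles. Let $H'\subset\mathrm{Int}\,D$ be a smooth ball obtained by adding a thin collar to $H$.

Removing the interior of $H$ does not change the fundamental group of $\mathrm{Int}\,D$. So the core of each $1$-handle is homotopic in $\mathrm{Int}\,D-\mathrm{Int}\,H$, relative to its ends, to an arc in the interior of $H'$. In dimension $n\ge4$, general position replaces these homotopies by an isotopy of the disjoint arcs.

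Shrink the $1$-handles towards their cores and apply the isotopy extension theorem. This gives a compactly supported diffeomorphism $\Psi$ of $\mathrm{Int}\,D$ with $\Psi(D')\subset H'$. Take $E=\Psi^{-1}(H')$. ∎

**Proof of the Rigidity Theorem.** Theorem 6.1 applies with $\kappa=0$, a fixed $v$, and every $\rho$. Hence each compact subset of $M$ lies in an open set diffeomorphic to $\mathbf R^n$. By the Brown–Stallings lemma [Mi], any smooth manifold with this property is diffeomorphic to $\mathbf R^n$. ∎

**Proof of the Finiteness Theorem.** The class is Gromov–Hausdorff precompact [G]. By the Bishop–Gromov inequality, $\mathrm{vol}\,B_\rho(p)\ge v'\rho^n$ for all $p$ and all $\rho\le1$, with $v'=v'(n,v,d)>0$. So Theorem 6.1 gives a constant $C=C(n,v,d)$ such that every ball of radius $s\le1/C$ is contractible in the concentric ball of radius $Cs$.

A precompact class of closed $n$-manifolds, $n\ge4$, with a common contractibility function contains only finitely many homeomorphism types [GPW], [F]. A closed topological manifold of dimension at least $5$ has only finitely many smooth structures up to diffeomorphism [KS]. ∎

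## Appendix A. Examples and Remaining Questions.

**Example A.1. (The case $k=n-1$).** Perelman [P₂] constructed a $4$-manifold with positive Ricci curvature, Euclidean volume growth, and more than one tangent cone at infinity. Colding and Naber [CN] constructed noncollapsed Ricci limits with non-unique tangent cones in every dimension $n\ge3$. So the range of $k$ in the Uniqueness Theorem cannot be enlarged.

**Example A.2. (Dimension four).** The Eguchi–Hanson metric on $T^*S^2$ is Ricci flat and has Euclidean volume growth. Perelman [P₁] found closed $4$-manifolds with positive Ricci curvature, volume bounded below, diameter bounded above, and arbitrarily large $b_2$. So in dimension four, $\mathrm{Ric}_2$ cannot be replaced by $\mathrm{Ric}_3$ in the Rigidity and Finiteness Theorems.

**Example A.3. (Isotropic curvature).** The condition weakly PIC1 requires that
$$R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}\ \ge\ 0$$
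for all orthonormal $4$-frames and all $\lambda\in[0,1]$. The case $\lambda=0$ is the condition $\mathrm{Ric}_2\ge0$. So the Rigidity Theorem contains the diffeomorphism theorem of He and Lee [HeL]. The Uniqueness Theorem applies to noncollapsed limits of such manifolds for all $n\ge4$.

**Example A.4. (No bound on sectional curvature).** Consider the curvature operator which equals $-1/2$ on $e_1\wedge e_2$ and the identity on its orthogonal complement. It has $\mathrm{Ric}_2\ge1/2$ and a negative sectional curvature. By local flexibility [BH], any large multiple of it occurs at a point of a metric on $S^n$ which has $\mathrm{Ric}_2>0$ and is $C^1$-close to the round metric. So the hypotheses of the Finiteness Theorem imply no lower bound on sectional curvature.

**Remark A.5.** Two questions are not settled here. One is whether the Rigidity and Finiteness Theorems hold for some $k$ with $3\le k\le n-2$; for these $k$ the topological conclusion is only the Handlebody Theorem. The other is whether Gromov's Betti number bound holds for $\mathrm{Ric}_2$ when collapsing is allowed.
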